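\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\all}[1]{\textbf{all}(\textsc{#1})}
\newcommand{\cantor}{2^\omega}
\newcommand{\baire}{\omega^\omega}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Qbd}{\Q_{\mathrm{bd}}}
\newcommand{\Qsl}{\Q_{\mathrm{sl}}}
\newcommand{\Qfl}{\Q_{\mathrm{fl}}}
\newcommand{\Quf}{\Q_{\mathrm{uf}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\restric}{{\upharpoonright}}
\DeclareMathOperator{\supp}{supp}
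\DeclareMathOperator{\cross}{cr}

\title{Separating regularity properties of the reals\\ while keeping the perfect set property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
From an inaccessible cardinal we obtain a model of ZF+DC in which every set of reals is Lebesgue measurable and has the Baire and perfect set properties, but some set is not Laver measurable, and hence some set is not Ramsey. More generally, we determine which combinations of the Baire property and of Lebesgue, Miller, Silver and Sacks measurability can hold for all sets. Every nonempty combination allowed by the known implications is consistent with the perfect set property and the failure of Laver measurability. We also show that the Ramsey and perfect set properties together imply neither Lebesgue measurability nor the Baire property. This extends a theorem of Laguzzi and answers two of his questions.
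\end{abstract}

\section{Introduction}
In Solovay's model every set of reals is Lebesgue measurable, has the Baire property and has the perfect set property \cite{So70}. Mathias added the Ramsey property to the list \cite{Ma77}. Whether such statements depend on one another in ZF+DC was first investigated by Shelah.

\begin{theorem}[Shelah, \cite{Sh84} and \cite{Sh85}]\
\begin{enumerate}
\item[(i)] Relative to ZFC, it is consistent with ZF+DC that all sets have the Baire property and some set is not Lebesgue measurable.
\item[(ii)] Relative to an inaccessible, it is consistent with ZF+DC that all sets are Lebesgue measurable and some set lacks the Baire property.
\end{enumerate}
\end{theorem}

The same question arises for the properties attached to tree forcings (see \cite{BL99} and \cite{BHL05}).

\begin{definition}
Let $\PP$ be Sacks, Silver, Miller, Laver or Mathias forcing, viewed as a poset of trees. A set $X$ is \emph{$\PP$-measurable} if every $T\in\PP$ has an extension $T'\in\PP$ whose body $[T']$ is contained in $X$ or disjoint from $X$.
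\end{definition}

We write $\textbf{all}(\PP)$ for the statement that all sets are $\PP$-measurable. For Mathias forcing this is $\all{Ramsey}$. For Cohen and random forcing we take it to mean $\all{Baire}$ and $\all{Lebesgue}$. The statement that all sets have the perfect set property is abbreviated PSP. The following implications between the seven statements are well known (see \cite{FFK14}):
\begin{equation}\label{diagram}
\begin{gathered}
\textsc{Ramsey}\Rightarrow\textsc{Laver}\Rightarrow\textsc{Miller}\Rightarrow\textsc{Sacks},\qquad
\textsc{Baire}\Rightarrow\textsc{Miller},\\
\textsc{Lebesgue}\Rightarrow\textsc{Silver}\Rightarrow\textsc{Sacks},\\
\textsc{Ramsey}\Rightarrow\textsc{Silver},\qquad \textsc{Baire}\Rightarrow\textsc{Silver}.
\end{gathered}
\end{equation}
For $\mathbf\Delta^1_3$ sets, Fischer, Friedman and Khomskii \cite{FFK14} realized all eighteen truth assignments compatible with (\ref{diagram}). Much less is known for larger classes. Friedman and Schrittesser \cite{FS20} proved a projective version of Shelah's second theorem. Horowitz and Shelah \cite{HS17}, and Larson and Zapletal \cite{LZ20}, showed that $\all{Lebesgue}$ is consistent with the existence of a mad family. The result we start from is the following.

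\begin{theorem}[Laguzzi, \cite{La14}]\label{laguzzi}
Relative to an inaccessible, there is a model of $\all{Silver}\wedge\neg\all{Miller}\wedge\neg\all{Lebesgue}$ in which $\omega_1$ is inaccessible by reals, that is, $\omega_1^{\LL[x]}<\omega_1$ for every real $x$.
\end{theorem}

We replace this single configuration by a classification, and strengthen the requirement on $\omega_1$ to PSP.

\begin{theorem}\label{main}
Assume that ZFC with an inaccessible cardinal is consistent.
\begin{enumerate}
\item[(i)] Let $\Sigma$ be a nonempty subset of $\{\textsc{Sacks},\textsc{Silver},\textsc{Miller},\textsc{Baire},\textsc{Lebesgue}\}$ closed under the implications (\ref{diagram}). There is a model of ZF+DC+PSP in which, among the seven properties, exactly those in $\Sigma$ hold for all sets.
\item[(ii)] There is a model of ZF+DC+PSP in which $\all{Ramsey}$ holds while $\all{Baire}$ and $\all{Lebesgue}$ fail.
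\end{enumerate}
In all these models $\omega_1$ is inaccessible by reals.
\end{theorem}

The hypothesis is optimal, since ZF+DC+PSP implies that $\omega_1$ is inaccessible in $\LL$ \cite{Sp57}. There are eight sets $\Sigma$ in (i). The set $\{\textsc{Sacks},\textsc{Silver}\}$ gives theorem \ref{laguzzi} with PSP added. The largest one shows that the three properties in Solovay's theorem do not jointly imply $\all{Ramsey}$, or even $\all{Laver}$. Removing \textsc{Lebesgue} from it gives a model of $\all{Baire}\wedge\neg\all{Lebesgue}$ with $\omega_1$ inaccessible by reals, as requested in \cite[Q6]{La14}. Removing \textsc{Baire} instead answers \cite[Q5]{La14}: $\all{Miller}$ does not imply $\all{Baire}$, even together with $\all{Lebesgue}$.

\begin{corollary}\label{pairs}
Under the same assumption, the only implications from one of the seven statements to another that are provable in ZF+DC+PSP are those following from (\ref{diagram}), with the possible exceptions of $\textsc{Laver}\Rightarrow\textsc{Silver}$ and $\textsc{Laver}\Rightarrow\textsc{Ramsey}$.
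\end{corollary}

We do not decide these two implications.

Our models are $\sigma$-closed extensions of Solovay's model. This approach goes back to Di Prisco and Todorcevic \cite{DT98}, who proved PSP in the extension by an ultrafilter. It was developed into a general theory by Larson and Zapletal \cite{LZ20}, and section \ref{bases} adapts their notions of balance and weak balance. The main difficulty is to keep the Baire property, which requires amalgamation over Cohen extensions. We use an idea from \cite{HS17}: two generic filters are built in turns, and one waits while the other moves. There it is applied over $\baire$-bounding extensions. What is new here is a system of weighted promises which guarantees that waiting is still possible after a Cohen real has been added.

Section \ref{preliminaries} collects standard facts, and section \ref{bases} gives a criterion for preserving regularity. Section \ref{withbaire} builds the two models of $\all{Baire}$. Section \ref{withoutbaire} builds the other models and finishes the proof. The last section lists what remains open.

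\section{Preliminaries}\label{preliminaries}
Any sequence of hereditarily finite sets counts as a real. The usual measure on $\cantor$ is $\mu$. We write $s\lhd t$ if $s$ is an initial segment of $t$, and $s^-$ for $s$ without its last entry. A compact $K\subseteq\baire$ is coded by the sequence of finite sets $K\restric n=\{y\restric n:y\in K\}$. Coded sets are always interpreted in the largest model under discussion.

Let $\kappa$ be inaccessible in $\LL$, let $G$ be $\mathrm{Coll}(\omega,{<}\kappa)$-generic over $\LL$, and let $\W=\LL(\mathbb R)^{\LL[G]}$. Unless we say otherwise, we work in $\W$. For a real $u$, a set is \emph{$u$-definable} if it is definable in $\W$ from $u$ and ordinals. Recall that $\LL[u]$ satisfies CH and that its elements are $u$-definable.

\begin{fact}[\cite{So70}, \cite{Ma77}]\label{solovay}\
\begin{enumerate}
\item[(i)] $\W$ satisfies ZF+DC+PSP and all seven statements in (\ref{diagram}). Every set is $u$-definable for some real $u$. If $A\in\LL[u]$ has size less than $\kappa$ there, then $\mathcal P(A)\cap\LL[u]$ is countable in $\W$.
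\item[(ii)] Let $E_0,E_1$ be nonempty $v$-definable sets of reals. In $\LL[v]$ there are a complete Boolean algebra $\A$ of size less than $\kappa$, complementary nonzero $e_0,e_1\in\A$ and a name $\dot w$, such that $\dot w^H\in E_i$ whenever $H\in\W$ is $\A$-generic over $\LL[v]$ and $e_i\in H$.
\end{enumerate}
\end{fact}

For a single set, (ii) is the usual consequence of the factor lemma and the homogeneity of the collapse. For two sets, take the direct product of the two algebras. Conditions in $\A$ are nonzero, forcing with $\A$ is computed in $\LL[v]$, and generic filters are taken from $\W$. By (i), every condition lies in such a filter.

We use the following standard facts; see \cite{BJ95}, \cite{Ma77}, \cite{Mi84}, and \cite{La14} for Silver trees of generic reals.

\begin{fact}\label{classical}\
\begin{enumerate}
\item[(i)] Random and Silver forcing are $\baire$-bounding.
\item[(ii)] Silver, Miller and Mathias forcing have the Laver property: if a function $f$ in the extension is bounded by a ground model function, then there is a ground model sequence $S$ with $|S(n)|\le 2^n$ and $f(n)\in S(n)$ for all $n$.
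\item[(iii)] For random, Silver and Miller forcing, a name for an element of $\cantor$ is given, below densely many trees $T$, by a continuous function on $[T]$ applied to the generic real.
\item[(iv)] A P-point generates an ultrafilter in the Miller extension.
\item[(v)] If $T$ is a Silver or Miller tree, every comeager subset of $[T]$ contains the body of a tree of the same kind.
\item[(vi)] If $\PP$ is Silver, Miller or Mathias forcing and $T\in\PP\cap\LL[u]$, then in $\W$ there is $T'\le T$ all of whose branches are $\PP$-generic over $\LL[u]$.
\end{enumerate}
\end{fact}

\begin{fact}[Kechris, \cite{Ke77}]\label{kechris}
An analytic subset of $\baire$ either is covered by countably many compact sets or contains the body of a Miller tree, and not both.
\end{fact}

\section{Bases and amalgamation}\label{bases}
Throughout, $\Q$ is a $\sigma$-closed preorder, definable in $\W$ without parameters, whose conditions are coded by reals. A $\Q$-generic extension $\W[g]$ satisfies ZF+DC and has the same reals as $\W$. In particular $\omega_1$ is inaccessible by reals in $\W[g]$.

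\paragraph{Preserving regularity.}
A \emph{$u$-base below $p$} is a nonempty, downward closed, $u$-definable set $O$ of conditions below $p$.

\begin{definition}
Let $O$ be a $u$-base and $u\in\LL[v]$. We say that $O$ \emph{amalgamates over $v$} if for all nonempty $v$-definable sets $E_0,E_1\subseteq O\times(\cantor\setminus\LL[v])$ there is $q^*\in\Q$ such that, for both $i<2$, the set
\[
\{z:\exists q\ge q^*\ (q,z)\in E_i\}
\]
contains a perfect set.

We say that $\Q$ \emph{respects} a forcing $\PP$ if, whenever $p\in\Q$ is coded in $\LL[u]$, there is a $u$-base below $p$ which amalgamates over $(u,x)$ for every $\PP$-generic real $x$ over $\LL[u]$. For the trivial forcing, read $u$ for $(u,x)$.
\end{definition}

\begin{lemma}\label{criterion}
If $\Q$ respects the trivial forcing, then $\W[g]\models\mathrm{PSP}$. If $\Q$ respects $\PP$, where $\PP$ is Cohen, random, Silver, Miller or Mathias forcing, then $\W[g]\models\textbf{all}(\PP)$.
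\end{lemma}
\begin{proof}
Let $p\in\Q$ and let $\tau$ be a name for a set of reals. Choose $u$ so that $\tau$ is $u$-definable and $p$ is coded in $\LL[u]$. Let $O$ be the base given by the hypothesis.

For PSP we may assume that $\tau$ names a subset of $\cantor$. Let $E$ be the set of pairs $(q,z)$ with $q\in O$, $z\in\cantor\setminus\LL[u]$ and $q\Vdash z\in\tau$. If $E$ is empty, every member of $O$ forces that $\tau$ is contained in the countable set $\cantor\cap\LL[u]$. Otherwise, amalgamation with $E_0=E_1=E$ gives $q^*\le p$ forcing a perfect set into $\tau$.

Now let $x$ be $\PP$-generic over $\LL[u]$. The sets $\{q\in O:q\Vdash x\in\tau\}$ and $\{q\in O:q\Vdash x\notin\tau\}$ are $(u,x)$-definable. If both were nonempty, we could amalgamate their products with $\cantor\setminus\LL[u,x]$ and get a condition forcing a contradiction. As $O$ is downward closed, all its members therefore decide $x\in\tau$, and in the same way. So any $q\in O$ forces that $\tau$ agrees with a set from $\W$ on the $\PP$-generic reals over $\LL[u]$.

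For Cohen and random forcing these reals form a comeager and a conull set, respectively, and we are done by fact \ref{solovay}(i). In the other cases, given $T\in\PP$, choose $u$ so that also $T\in\LL[u]$. Shrink $T$ first by fact \ref{classical}(vi), and then by $\textbf{all}(\PP)$ in $\W$.
\end{proof}

\paragraph{Schemes.}
Let $\A\in\LL[v]$ be a complete Boolean algebra of size less than $\kappa$. A \emph{scheme} is a family $\langle r_s:s\in2^{<\omega},\ |s|\ge1\rangle$ of conditions, decreasing along branches, such that for each $t\in\cantor$ the conditions $r_s$ with $s\lhd t$ generate a generic filter $H_t$. We write $w^t$ for $\dot w^{H_t}$. If $\dot w$ names a real, then $t\mapsto w^t$ is continuous. Consequently, if $\dot K$ names a compact set, then
\[
K^{[s]}=\bigcup\{K^t:s\lhd t\}
\]
is compact for every $s\in 2^{<\omega}$.

A code for a member of a base $O$ is understood to include the countably many objects witnessing membership in $O$. These will be specified for each poset. Given $E_0,E_1$ as in the definition of amalgamation, fact \ref{solovay}(ii) applied to codes yields $\A,e_0,e_1$ and names $\dot q,\dot z$. Since $\dot z$ is forced to be new, every condition has two extensions forcing incompatible initial segments of $\dot z$. To prove amalgamation it suffices to find a scheme such that
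\begin{equation}\label{goal}
\parbox{0.85\textwidth}{$r_{\langle i\rangle}\le e_i$ for $i<2$; for $|s|\ge1$ the conditions $r_{s^\frown0}$ and $r_{s^\frown1}$ force incompatible initial segments of $\dot z$; and the conditions $q^t$, $t\in\cantor$, have a common lower bound.}
\end{equation}
Indeed, $t\mapsto z^t$ is then continuous and injective on each half of $\cantor$.

\paragraph{Balanced bases.}
For the posets of section \ref{withoutbaire}, any sufficiently generic scheme will do.

\begin{definition}
A base $O$ is \emph{balanced over $v$} if the following holds for every $\A$ as above and every name $\dot q$ which is evaluated by all generic filters as a code for a member of $O$. There are dense open sets $D_n\subseteq(\A\setminus\{0\})^{2^n}$, $n\ge1$, such that for every scheme with $\langle r_s:s\in2^n\rangle\in D_n$ for all $n$, the conditions $q^t$ have a common lower bound.

We define ``$\Q$ is \emph{balanced for} $\PP$'' like ``$\Q$ respects $\PP$'', with balance in place of amalgamation.
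\end{definition}

\begin{lemma}\label{balanced}
If $\Q$ is balanced for $\PP$, then it respects $\PP$. The product of two posets balanced for $\PP$ is balanced for $\PP$.
\end{lemma}
\begin{proof}
Build a scheme level by level, starting below $e_0,e_1$. At level $n$, extend the tuple into $D_n$, and extend each coordinate into the $n$th dense open subset of $\A$ lying in $\LL[v]$. Then split each coordinate according to $\dot z$. This gives (\ref{goal}). For products, take the product of the bases and intersect the sets $D_n$.
\end{proof}

\section{Baire without Laver and Lebesgue}\label{withbaire}
We define two posets at once. For $\D_0$ let $\cJ=\{\emptyset\}$, and for $\D_1$ let $\cJ$ be the family of all clopen subsets of $\cantor$.

\paragraph{Promises.}
A \emph{block} is a triple $\beta=(n_\beta,m_\beta,U_\beta)$, where $n_\beta<m_\beta<\omega$ and $U_\beta\in\cJ$ depends only on the first $m_\beta$ coordinates. There are finitely many blocks with a given $m_\beta$.

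\begin{definition}
A \emph{promise} is a function $\pi$ giving each block a weight $\pi(\beta)\in\{0,1,\frac12,\dots,\frac1{m_\beta}\}$, such that
\begin{enumerate}
\item[(P1)] $\cross_\pi(k):=\sum\{\pi(\beta):n_\beta\le k\le m_\beta\}$ is finite for each $k$ and tends to $0$;
\item[(P2)] $\sum\{2^{n_\beta}\mu(U_\beta):\pi(\beta)>0\}<\infty$.
\end{enumerate}
Its \emph{support} is $\supp\pi=\{m_\beta:\pi(\beta)>0\}$.

Let $a\subseteq\omega$ and $K\subseteq\cantor$. The pair $(a,K)$ \emph{hits} $\beta$ if $a\cap[n_\beta,m_\beta]\ne\emptyset$ or $K\cap U_\beta\ne\emptyset$. It \emph{evades} $\pi$ if the blocks it hits have finite total weight under $\pi$. It evades a set of promises if it evades each member. We apply these words to $a$ or $K$ alone by taking the other coordinate empty.
\end{definition}

The pairs evading $\pi$ are closed under subsets and finite unions. Promises are ordered pointwise, and the maximum $\pi\vee\pi'$ of two promises is a promise. A pair evading a set of promises evades the ideal it generates.

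\begin{definition}
A condition in $\D_0$ or $\D_1$ is a pair $p=(\Pi_p,Y_p)$, where $\Pi_p$ is a countably generated ideal of promises and $Y_p\subseteq\cantor$ is $\sigma$-compact and null. We put $q\le p$ if there are promises $\pi_j$ and compact null sets $K_j$, $j<\omega$, such that
\begin{itemize}
\item each $(\supp\pi_j,K_j)$ evades $\Pi_p$;
\item $\Pi_q$ is generated by $\Pi_p$ and the $\pi_j$, and $Y_q=Y_p\cup\bigcup_jK_j$.
\end{itemize}
\end{definition}

We may always take the $\pi_j$ and the $K_j$ increasing in $j$. The relation is transitive, and the coordinatewise union of a descending $\omega$-sequence is a lower bound. The second coordinate plays a role only for $\D_1$.

Let $\gamma_i=(n_i,m_i,U_i)$, $i<\omega$, be blocks with $m_i\le n_{i+1}$ and $\mu(U_i)\le4^{-n_i}$. Giving $\gamma_i$ weight $1/(i+1)$ and all other blocks weight $0$ defines a promise, which we call \emph{harmonic}.

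\begin{lemma}\label{room}
If $p$ is coded in $\LL[u]$, there is $f_p\in\baire\cap\LL[u]$ such that $\{m_i:i<\omega\}$ evades $\Pi_p$ whenever $m_i\ge f_p(i)$ for almost all $i$. In particular, adding to $\Pi_p$ a harmonic promise with such right endpoints gives an extension of $p$.
\end{lemma}
\begin{proof}
Let $\rho_0\le\rho_1\le\cdots$ generate $\Pi_p$. Choose $f_p(i)$ so that $\cross_{\rho_i}(k)\le2^{-i}$ for all $k\ge f_p(i)$.
\end{proof}

\begin{lemma}\label{Dfails}
Both posets force $\neg\all{Laver}$, and $\D_1$ forces $\neg\all{Lebesgue}$.
\end{lemma}
\begin{proof}
For strictly increasing $x\in\baire$, let $\pi_x$ be the harmonic promise on the blocks $(x(i),x(i+1),\emptyset)$. Put $Z=\{x:\exists p\in g\ \pi_x\in\Pi_p\}$. Given $p$ and a Laver tree $T$ of increasing sequences, choose $x,x'\in[T]$ such that
\[
f_p(i)\le x(i)<x'(i)<x(i+1)\quad\text{for almost all }i.
\]
Let $q\le p$ be obtained by adding $\pi_x$, so that $q\Vdash x\in\dot Z$. We claim that $q\Vdash x'\notin\dot Z$.

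Otherwise $\pi_{x'}\le\rho\vee\pi_x\vee\sigma$ for some $\rho\in\Pi_p$ and some $\sigma$ whose support evades $\pi_x$. Let $\beta_i=(x'(i),x'(i+1),\emptyset)$. For almost all $i$ we have $\pi_x(\beta_i)=0$, and so $\rho(\beta_i)\ge1/(i+1)$ or $\sigma(\beta_i)>0$. The sum of $1/(i+1)$ over the indices of the first kind is finite, because the range of $x'$ hits every $\beta_i$ and evades $\rho$. For almost every index of the second kind, $x'(i+1)\in\supp\sigma$ lies in the block of $\pi_x$ of weight $1/(i+2)$, so this sum is finite as well. This contradicts the divergence of the harmonic series. By density, $Z$ is not Laver measurable.

For $\D_1$, put $Y=\bigcup_{p\in g}Y_p$. Let $p$ and a closed set $C$ of positive measure be given. By (P2) and the Borel--Cantelli lemma, $\{y\}$ evades $\Pi_p$ for almost every $y$. So there is $q\le p$ with $Y_q\cap C\neq\emptyset$. Next pick $z\in C\setminus Y_q$, and add to $q$ a harmonic promise with $U_i=\{y:y\restric2n_i=z\restric2n_i\}$. No set containing $z$ evades this promise, so the resulting condition forces $z\notin\dot Y$. Thus both $Y$ and its complement meet every closed set of positive measure.
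\end{proof}

\paragraph{Full conditions.}
Call a sequence of blocks $\langle(n,m_n,U_n):n<\omega\rangle$ a \emph{test} if $\mu(U_n)\le4^{-n}$ for all $n$. Its \emph{enlargements} are the blocks $(n,m,U_n)$ with $m\ge m_n$. A condition $\bar p$ is \emph{full over $v$} if, for every test in $\LL[v]$, some member of $\Pi_{\bar p}$ gives infinite total weight to the enlargements of that test.

\begin{lemma}\label{full}
Let $p$ be coded in $\LL[u]$. Let $\bar p$ be obtained by adding to $\Pi_p$ all promises in $\LL[u]$ whose supports evade $\Pi_p$. Then $\bar p$ is a $u$-definable extension of $p$. It is full over $u$, and over $(u,x)$ for every Cohen real $x$ over $\LL[u]$. For $\D_0$ it is also full over $(u,x)$ for every random real $x$ over $\LL[u]$.
\end{lemma}
\begin{proof}
The first assertion holds because $\LL[u]$ has only countably many reals.

Work in $\LL[u]$ and fix a Cohen name for a test. Split $\omega$ into consecutive finite intervals $J_k$ with $\sum_{i\in J_k}1/(i+1)\ge1$. List the Cohen conditions as $c_k$, each infinitely often. We define blocks $\gamma_i=(n_i,m_i,U_i)$ with $n_0=0$ and $n_{i+1}=m_i$. As $i$ runs through $J_k$, strengthen $c_k$ successively to decide the $n_i$th block of the test, say as $(n_i,m,U)$, and put
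\[
\gamma_i=(n_i,\max\{m,f_p(i)\},U).
\]
Let $c'_k\le c_k$ be the condition reached at the end of $J_k$.

The harmonic promise on the $\gamma_i$ belongs to $\Pi_{\bar p}$ by lemma \ref{room}. A Cohen real extends $c'_k$ for infinitely many $k$, and each such $k$ contributes enlargements of total weight at least $1$. This proves fullness over Cohen extensions, and hence over $u$. For $\D_0$ a test is just a function $n\mapsto m_n$, so the last assertion follows from fact \ref{classical}(i).
\end{proof}

\paragraph{Amalgamation by taking turns.}
The next lemma is the core of the paper.

\begin{lemma}\label{turns}
Let $\bar p$ be as in lemma \ref{full}. If $u\in\LL[v]$ and $\bar p$ is full over $v$, then $O=\{q:q\le\bar p\}$ amalgamates over $v$.
\end{lemma}
\begin{proof}
Fix promises $\rho_0\le\rho_1\le\cdots$ generating $\Pi_{\bar p}$, each of which lies in $\LL[u]$. A code for $q\in O$ includes increasing sequences $\pi_j,K_j$ witnessing $q\le\bar p$. So we are given $\A,e_0,e_1$ and names $\dot\pi_j,\dot K_j,\dot z$, and we must find a scheme satisfying (\ref{goal}).

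\medskip\noindent\textsc{Step 1: resting conditions.}
The \emph{$l$-data below $n$} are the sets $K_j\restric n$ and the values $\pi_j(\beta)$, for $j\le l$ and $m_\beta<n$. There are finitely many possibilities for these data. For $j\le l$, they determine which blocks with $m_\beta<n$ are hit by $(\supp\pi_j,K_j)$.

Say that $r\in\A$ is \emph{$l$-resting}, with \emph{time} $n$ and \emph{tolerance} $\delta>0$, if the following hold.
\begin{enumerate}
\item[(R1)] $r$ decides the $l$-data below $n$.
\item[(R2)] $r$ forces each of the following to be at most $4^{-l}$:
\begin{enumerate}
\item[(a)] $\cross_{\dot\pi_l}(k)$, for every $k\ge n$;
\item[(b)] $\sum\{2^{n_\beta}\mu(U_\beta):\dot\pi_l(\beta)>0,\ m_\beta\ge n\}$;
\item[(c)] $\sum\{\rho_l(\beta):m_\beta\ge n,\ (\supp\dot\pi_l,\dot K_l)\text{ hits }\beta\}$;
\item[(d)] $\mu(\{y:y\restric n\in\dot K_l\restric n\})$.
\end{enumerate}
\item[(R3)] For every $m$ and every $C\in\cJ$ with $\mu(C)\le\delta$, some $r'\le r$ forces $\supp\dot\pi_l\cap[n,m]=\emptyset$ and $\dot K_l\cap C=\emptyset$.
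\end{enumerate}

We claim that for all $r$, $l$ and $n_0$, some $l$-resting extension of $r$ has time at least $n_0$. In every generic extension the inequalities in (R2) hold for all large $n$. After strengthening $r$ and increasing $n_0$, we may therefore assume that $r$ forces them for all $n\ge n_0$.

Work in $\LL[v]$. For each $n\ge n_0$, partition $r$ into finitely many conditions, say $d_n$ of them, according to the $l$-data below $n$. Suppose that none of them is resting with time $n$, for any $n\ge n_0$. Then each has a counterexample $(m,C)$ to (R3) for $\delta=4^{-n}/d_n$. Let $U_n$ be the union of these $d_n$ sets $C$. Let $m_n$ exceed these $d_n$ numbers $m$ and be so large that $(n,m_n,U_n)$ is a block. Using $(n,n+1,\emptyset)$ for $n<n_0$, we obtain a test in $\LL[v]$.

Now $r$ forces that $(\supp\dot\pi_l,\dot K_l)$ hits every enlargement with left endpoint at least $n_0$. By fullness and (P1), these blocks have infinite total weight under some member of $\Pi_{\bar p}$. But for a generic filter containing $r$, the pair $(\supp\pi_l,K_l)$ evades $\Pi_{\bar p}$. This contradiction proves the claim.

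\medskip\noindent\textsc{Step 2: the scheme.}
Enumerate the dense open subsets of $\A$ lying in $\LL[v]$ as $\Delta_1,\Delta_2,\dots$. Begin with $1$-resting conditions $r_{\langle i\rangle}\le e_i$. We produce further resting conditions by a sequence of \emph{moves}, recording a time and a tolerance for each. A move from an $l$-resting condition $r$ produced earlier, with time $n$ and tolerance $\delta$, goes as follows.
\begin{enumerate}
\item Choose a \emph{starting point} $b$ above all times recorded so far, such that $2^{2-b}$ is below all tolerances recorded so far.
\item Let $C$ be the union of the traces, defined in 4, of all moves made after $r$ was produced. By (R3), take $r'\le r$ forcing $\supp\dot\pi_l\cap[n,b]=\emptyset$ and $\dot K_l\cap C=\emptyset$.
\item Produce two $(l+1)$-resting conditions $r^0,r^1\le r'$ in $\Delta_l$, with times $n^0,n^1>b$, which force incompatible initial segments of $\dot z$.
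\item The \emph{trace} of the move is the union of the sets $U_\beta$ such that, for some $i<2$, we have $b\le n_\beta<m_\beta<n^i$ and $r^i\Vdash\dot\pi_l(\beta)>0$.
\end{enumerate}
The trace belongs to $\cJ$. By (R2)(b) for $r$, it has measure at most $2^{1-b}$. Starting points increase strictly from move to move. So if $b'$ is the first starting point chosen after $r$ was produced, then $\mu(C)\le2^{2-b'}\le\delta$. This justifies the use of (R3).

For $l=1,2,\dots$ in turn, and for each $s\in2^l$, make two moves from $r_s$. Let $r_{s^\frown0}$ be an output of the first move and $r_{s^\frown1}$ an output of the second, chosen to force incompatible initial segments of $\dot z$. This is possible: a string comparable with two incompatible strings is an initial segment of their common part, so two such strings cannot be incompatible with each other. We have obtained a scheme with the first two properties in (\ref{goal}).

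Write $n_s$ for the time of $r_s$. For $|s|\ge2$, let $b_s$ be the starting point of the move which produced $r_s$, and put $I_s=[b_s,n_s)$. Different nodes come from different moves, so the intervals $I_s$ are pairwise disjoint. Put $\varepsilon_s=4^{1-|s|}$. This is the bound in (R2) for $r_{s^-}$, and $\sum_s\varepsilon_s<\infty$.

\medskip\noindent\textsc{Step 3: the condition $q^*$.}
For $j\ge1$, put
\[
\pi_j^*=\max_{t\in\cantor}\pi_j^t,\qquad K_j^*=K_j^{[\emptyset]},\qquad N_j=\max\{n_s:|s|=j\}.
\]
By (R2)(d), $\mu(K^*_j)\le2^l4^{-l}$ for all $l\ge j$. So $K^*_j$ is a compact null set.

Suppose $m_\beta\ge N_j$ and $t\in\cantor$. There is a unique $s\lhd t$ with $|s|>j$ and $n_{s^-}\le m_\beta<n_s$. The condition $r_s$ decides $\dot\pi_j(\beta)$. If the value is positive, then $m_\beta\in I_s$ by item 2 of the move. Since the intervals are disjoint, we conclude:
\begin{equation}\label{local}
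\parbox{0.85\textwidth}{if $m_\beta\ge N_j$ and $\pi^*_j(\beta)>0$, then $m_\beta\in I_s$ for a unique $s$, and $|s|>j$; moreover $\pi^t_j(\beta)=\pi^*_j(\beta)$ if $s\lhd t$, and $\pi^t_j(\beta)=0$ otherwise.}
\end{equation}
Call such a block \emph{$j$-short} if $[n_\beta,m_\beta]\subseteq I_s$. The blocks in (\ref{local}) which belong to a given $s$ and are not $j$-short all contain $b_s$. By (R2)(a) for $r_{s^-}$, their total weight is at most $\varepsilon_s$. Only finitely many blocks have $m_\beta<N_j$. Hence
\begin{equation}\label{short}
\text{the blocks which are not $j$-short have finite total weight under $\pi^*_j$.}
\end{equation}

By (\ref{short}), the contribution of these blocks to $\cross_{\pi_j^*}(k)$ tends to $0$. The $j$-short blocks contribute at most $\varepsilon_s$ if $k\in I_s$, and nothing if $k$ lies in no $I_s$. So $\pi^*_j$ satisfies (P1). It satisfies (P2) because, by (R2)(b), the blocks belonging to $s$ contribute at most $\varepsilon_s$ to that sum. Thus $\pi^*_j$ is a promise.

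Next we check that $(\supp\pi^*_j,K^*_j)$ evades $\rho_l$ for each $l\ge j$. Suppose that it hits $\beta$, where $m_\beta\ge N_l$. Then $(\supp\pi^t_j,K^t_j)$ hits $\beta$ for some $t$. This is forced by $r_s$, where $s\lhd t$, $|s|>l$ and $n_{s^-}\le m_\beta<n_s$. For a fixed $s$, the blocks arising in this way have total $\rho_l$-weight at most $\varepsilon_s$, by (R2)(c) for $r_{s^-}$. Summing over $s$, we see that $(\supp\pi^*_j,K^*_j)$ evades $\Pi_{\bar p}$.

Let $q^*\le\bar p$ be obtained by adding all the $\pi^*_j$ and $K^*_j$.

\medskip\noindent\textsc{Step 4: $q^*\le q^t$ for every $t$.}
Fix $t$. Let $\sigma_j$ agree with $\pi^*_j$ where $\pi_j^*>\pi^t_j$, and vanish elsewhere. Then $\pi^*_j=\pi^t_j\vee\sigma_j$. So $q^*$ is obtained from $q^t$ by adding the promises $\sigma_j$ and the countably many compact sets $K^{[w]}_j$, where $w\in2^{<\omega}$ is not an initial segment of $t$. By step 3, $\supp\sigma_j$ and $K_j^{[w]}$ evade $\Pi_{\bar p}$.

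It remains to show that they evade each $\pi^t_i$, $i\ge1$. By (\ref{short}), it is enough that they hit only finitely many $i$-short blocks $\beta$ with $\pi^t_i(\beta)>0$. By (\ref{local}), each such block lies inside an interval $I_s$ with $s\lhd t$.

Again by (\ref{local}), $\supp\sigma_j\setminus N_j$ is disjoint from all these intervals. This settles the case of $\sigma_j$.

For $K_j^{[w]}$, discard finitely many blocks so that $|s|>\max\{i,j,|w|\}$. The set $U_\beta$ is contained in the trace of the move $M$ which produced $r_s$. Let $w\lhd t'\in\cantor$, and let $s'$ be the longest initial segment of $t'$ such that $r_{s'}$ was produced before $M$. Then $|s'|\ge|s|-1\ge j$. Since $s$ is not an initial segment of $t'$, the next condition along $t'$ was produced by a move later than $M$. By item 2, that condition forces $\dot K_{|s'|}$ to miss the trace of $M$. Hence $K_j^{t'}\cap U_\beta=\emptyset$. As $t'$ was arbitrary, $K_j^{[w]}$ does not hit $\beta$.
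\end{proof}

Lemmas \ref{full} and \ref{turns} show that both posets respect the trivial forcing and Cohen forcing, and that $\D_0$ respects random forcing. With lemmas \ref{criterion} and \ref{Dfails}, this gives the following.

\begin{corollary}\label{Dmodels}
Both $\D_0$ and $\D_1$ force $\mathrm{PSP}\wedge\all{Baire}\wedge\neg\all{Laver}$. Moreover, $\D_0$ forces $\all{Lebesgue}$ and $\D_1$ forces its negation.
\end{corollary}

\section{The models without Baire}\label{withoutbaire}
The remaining models come from four posets and their products.

\paragraph{Slaloms.}
A \emph{slalom} is a sequence $S$ of nonempty finite sets, and $[S]=\prod_nS(n)$. For the poset $\Qbd$ we work in the space $X=\baire$, and every slalom in $X$ is \emph{admissible}. For $\Qsl$ we work in $X=\prod_n\{0,1\}^{2^n}$, identified with $\cantor$ by concatenation. Here a slalom in $X$ is admissible if for some $k$ we have $|S(n)|\le2^{k(n+1)}$ for all $n$.

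In both posets a condition is a pair $p=(Y_p,F_p)$, where $F_p$ is a countable union of sets $[S]$ with $S$ admissible, and $Y_p\subseteq F_p$ is $\sigma$-compact. We put $q\le p$ if
\[
F_q\supseteq F_p,\qquad Y_q\cap F_p=Y_p,\qquad Y_q\setminus Y_p\text{ is $\sigma$-compact}.
\]
Coordinatewise unions show that the posets are $\sigma$-closed. The two notions of admissibility come from the unbounded reals of \cite{Sh85} and the unreachable reals of \cite{La14}. The posets are variants of the Lusin posets of \cite{LZ20}, with compact sets in place of points so that PSP can survive.

\begin{lemma}\label{slalomfails}
$\Qbd$ forces $\neg\all{Miller}$, and $\Qsl$ forces $\neg\all{Baire}\wedge\neg\all{Lebesgue}$.
\end{lemma}
\begin{proof}
Let $Y=\bigcup_{p\in g}Y_p$. Suppose that $C\in\W$ is a subset of $X$ not covered by countably many sets $[S]$ with $S$ admissible. Given $p$, pick two points of $C\setminus F_p$. Add both to $F_p$ and just one to $Y_p$. By density, $C$ meets both $Y$ and its complement.

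For $\Qbd$ this applies to the body of any Miller tree. For $\Qsl$ the sets $[S]$ are closed and null, hence nowhere dense. So it applies to every Borel set which is not null or not meager.
\end{proof}

\begin{lemma}\label{slalombalanced}
$\Qbd$ is balanced for the trivial, random and Silver forcings. $\Qsl$ is balanced for the trivial, Silver, Miller and Mathias forcings.
\end{lemma}
\begin{proof}
Let $p$ be coded in $\LL[u]$. Let $\bar F$ be the union of the sets $[S]$ for admissible $S\in\LL[u]$, and let $O$ be the set of conditions below $(Y_p,\bar F)$. Let $v=(u,x)$, with $x$ generic for one of the listed forcings. By fact \ref{classical}(i) and (ii), every admissible slalom in $\LL[v]$ is contained coordinatewise in an admissible slalom from $\LL[u]$. For $\Qsl$, apply the Laver property to the function $n\mapsto S(n)$, and take the union of the at most $2^n$ candidates of size at most $2^{k(n+1)}$.

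A code for $q\in O$ consists of admissible slaloms $S_j$ with $F_q=\bigcup_j[S_j]$, their constants $k_j$ in the case of $\Qsl$, and compact sets $K_j$ with $Y_q\setminus Y_p=\bigcup_jK_j$. Each $K_j$ is disjoint from $\bar F$. Fix $\A$-names for these objects.

Given $r,r'\in\A$ and $i,j$, we claim that there are $m$ and extensions of $r$ and $r'$ deciding $[\dot S_i]\restric m$ and $\dot K_j\restric m$, respectively, to be disjoint sets. In $\LL[v]$, take a descending sequence below $r$ which decides $\dot k_i$ and then all values of $\dot S_i$. The values form an admissible slalom $S\in\LL[v]$, so $[S]\subseteq\bar F$. For a generic filter containing $r'$, the compact sets $K_j$ and $[S]$ are disjoint. Hence their restrictions to some $m$ are disjoint. Extend $r'$ within that filter to decide $\dot K_j\restric m$, and go far enough along the sequence below $r$. This proves the claim.

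Let $D_n$ consist of the tuples in which each $r_s$ decides $\dot k_j$ and $\dot S_j\restric(n+1)$ for $j\le n$, and each pair $r_s,r_{s'}$ with $s\ne s'$ is as in the claim for all $i,j\le n$. This set is dense and open. Consider a scheme passing through all the $D_n$. Then $K^{t'}_j\cap F_{q^t}=\emptyset$ whenever $t\ne t'$.

The set $S^*_j(n)=\bigcup_tS^t_j(n)$ is a union of at most $2^{\max\{n,j,1\}}$ different sets, and $k_j^t$ takes finitely many values. So $S^*_j$ is admissible. Put
\[
q^*=\Big(Y_p\cup\bigcup_jK_j^{[\emptyset]},\ \bigcup_j[S^*_j]\Big).
\]
For each $t$, the set $Y_{q^*}\setminus Y_{q^t}$ is the union of the compact sets $K_j^{[w]}$ with $w$ not an initial segment of $t$. It misses $F_{q^t}$, so $q^*\le q^t$.
\end{proof}

\paragraph{Filters.}
A family $\cH\subseteq\mathcal P(\omega)$ is \emph{hereditary} if it is closed under subsets. If $\cH$ is also compact and $a\notin\cH$, then some finite subset of $a$ is not in $\cH$. A \emph{tail} of $a$ is a set $a\setminus n$.

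A condition in $\Qfl$ is a pair $p=(a_p,\cB_p)$. Here $\cB_p$ is a countable union of compact hereditary families which contains $\emptyset$ and is closed under finite changes, and $a_p\subseteq\omega$ is not in $\cB_p$. We put $q\le p$ if $a_q\subseteq^*a_p$ and $\cB_q\supseteq\cB_p$. Note that we can extend $p$ by adding countably many compact hereditary families containing no tail of $a_p$, and closing under finite changes. Let $\Quf$ be the suborder in which $\cB_p$ is always the family of finite sets. This is just $\mathcal P(\omega)/\mathrm{fin}$.

Both posets are $\sigma$-closed. Given a descending sequence $(a_n,\cB_n)$, write $\cB=\bigcup_n\cB_n=\bigcup_j\cH_j$ with each $\cH_j$ compact and hereditary. No $a_n$ lies in $\cB$. So there are finite sets $d_j\subseteq a_0\cap\dots\cap a_j$ with $d_j\notin\cH_j$, and $(\bigcup_jd_j,\cB)$ is a lower bound.

\begin{lemma}\label{filterfails}
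Both posets force $\neg\all{Baire}\wedge\neg\all{Laver}$, and $\Quf$ forces $\neg\all{Silver}$.
\end{lemma}
\begin{proof}
Let $\cF$ be the filter generated by the tails of the sets $a_p$, $p\in g$. Fix a condition $(a,\bigcup_j\cH_j)$, with the $\cH_j$ increasing.

Each set $\{c:a\cap c\in\cH_j\}$ is closed and nowhere dense. So any comeager set has a member which some extension forces into $\cF$. Thus $\cF$ is not meager. It is not comeager either, being disjoint from its image under complementation. By the zero-one law it lacks the Baire property.

For increasing $x$, put $c_x=\bigcup_k[x(2k),x(2k+1))$. Any Laver tree of increasing sequences has a branch $x$ with $a\cap[x(k),x(k+1))\notin\cH_k$ for almost all $k$. We can then force either $c_x$ or its complement into $\cF$, as we please. Doing this twice shows that $\{x:c_x\in\cF\}$ and its complement both meet the body of the tree.

For $\Quf$ the filter $\cF$ is a nonprincipal ultrafilter. Consider the set of $y\in\cantor$ such that $\{n:\sum_{i\le n}y(i)\text{ is even}\}\in\cF$. Changing one bit of $y$ changes membership in this set, so it is not Silver measurable.
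\end{proof}

\begin{lemma}\label{dichotomy}
Let $p\in\Qfl$ and let $T$ be a random, Silver or Miller condition. Let $x\mapsto\cH(x)$ be a continuous map from $[T]$ to codes of compact hereditary families. Then there are $q\le p$ and $T'\le T$ such that either some tail of $a_q$ lies in $\cH(x)$ for all $x\in[T']$, or $\cH(x)\subseteq\cB_q$ for all $x\in[T']$.
\end{lemma}
\begin{proof}
The argument uses only ZF+DC. Write $p=(a,\bigcup_j\cH_j)$. If one of the closed sets $\{x:a\setminus n\in\cH(x)\}$ contains the body of a condition, we are done. Otherwise they are all null in the random case, and all nowhere dense in $[T]$ in the other cases. After shrinking $T$, we may assume that no $\cH(x)$ contains a tail of $a$.

In the random and Silver cases $[T]$ is compact. So $\bigcup_x\cH(x)$ is a compact hereditary family, and we add it to $\cB_p$.

In the Miller case, identify $[a]^\omega$ with a closed subset of $\baire$ by increasing enumeration. Apply fact \ref{kechris} to the analytic set
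\[
A=\{a\setminus b:b\in\cH(x),\ x\in[T]\}\subseteq[a]^\omega.
\]
Suppose first that $A$ is covered by compact sets $C_k\subseteq[a]^\omega$, $k<\omega$. The families $\{b:\exists c\in C_k\ b\cap c=\emptyset\}$ are compact and hereditary, contain no tail of $a$, and together cover every $\cH(x)$. Add them to $\cB_p$.

Suppose next that $[R]\subseteq A$ for a Miller tree $R$. We build a Miller subtree $R'$ in $\omega$ steps, starting with the first splitting node. At each step we give a splitting node already chosen one more immediate successor, and extend it to a splitting node. Each chosen splitting node is served infinitely often. After step $j$ we pick a finite $d_j\subseteq a$ with $d_j\notin\cH_j$, lying above all numbers used so far. From then on we use only successors above $d_j$.

The set $a'=\bigcup_jd_j$ is disjoint from every branch of $R'$, and $q=(a',\cB_p)$ extends $p$. Let $Z$ be the closed set $\{x\in[T]:a'\in\cH(x)\}$. If $a\setminus b\in[R']$ and $b\in\cH(x)$, then $a'\subseteq b$, and so $x\in Z$. Thus
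\[
[R']\subseteq\{a\setminus b:b\in\cH(x),\ x\in Z\}.
\]
If $Z$ were $\sigma$-compact, the right side would be a $\sigma$-compact subset of $[a]^\omega$, which is impossible. By fact \ref{kechris}, $Z$ contains the body of a Miller tree $T'$, as required.
\end{proof}

\begin{lemma}\label{filterbalanced}
$\Qfl$ is balanced for the trivial, random, Silver and Miller forcings. $\Quf$ is balanced for the trivial and Miller forcings.
\end{lemma}
\begin{proof}
Let $p$ be coded in $\LL[u]$. In $\LL[u]$ we build a descending sequence $\langle(a_\alpha,\cB_\alpha):\alpha<\omega_1^{\LL[u]}\rangle$ below $p$. It is countable in $\W$, so its lower bounds form a $u$-base $O$. Let $\bar\cF$ be the filter generated by the tails of the $a_\alpha$, and let $\bar\cB=\bigcup_\alpha\cB_\alpha$. Let $v=(u,x)$, with $x$ generic for one of the listed forcings.

For $\Quf$, use CH to make $\bar\cF$ a P-point in $\LL[u]$. By fact \ref{classical}(iv), it generates an ultrafilter in $\LL[v]$. Let $\dot a$ be an $\A$-name for a member of $O$. For $r\in\A$, the set $\{k:\exists r'\le r\ (r'\Vdash k\in\dot a)\}$ lies in $\LL[v]$ and meets every member of $\bar\cF$. So it belongs to $\bar\cF$. Hence the set $D_n$ of tuples whose coordinates all force one and the same $k_n\ge n$ into $\dot a$ is dense and open. For a scheme through these sets, $\{k_n:n\ge1\}$ gives a common lower bound.

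For $\Qfl$, use CH to apply lemma \ref{dichotomy} in $\LL[u]$ to all trees and continuous maps in turn. The two alternatives of that lemma are $\mathbf\Pi^1_1$ statements, hence absolute. By fact \ref{classical}(iii) and genericity, every compact hereditary family coded in $\LL[v]$ either meets $\bar\cF$ or is contained in $\bar\cB$. The constant maps take care of the trivial forcing.

Let $\dot a$ and an increasing sequence $\dot\cH_j$ name a code for a member of $O$. For $r\in\A$, let $\cH^r$ be the compact hereditary family whose finite members are the sets $d$ such that some $r'\le r$ forces $d\subseteq\dot a$. It is coded in $\LL[v]$. It contains the value of $\dot a$ under any generic filter containing $r$, so it is not contained in $\bar\cB$. Hence it has a member $b_r\in\bar\cF$.

Let $D_n$ consist of the tuples such that for each $s\in2^n$ there is a finite set $d_s$ with
\[
r_s\Vdash d_s\notin\dot\cH_n\qquad\text{and}\qquad r_{s'}\Vdash d_s\subseteq\dot a\ \text{ for all }s'\in2^n.
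\]
This set is open. To see that it is dense, treat one $s$ at a time. The set $b=\bigcap_{s'\ne s}b_{r_{s'}}$ is in $\bar\cF$. For a generic filter containing $r_s$ we have $a\subseteq^*b$, so some finite $d_s\subseteq a\cap b$ is not in $\cH_n$. Extend $r_s$ to force $d_s\subseteq\dot a$ and $d_s\notin\dot\cH_n$. As $d_s\subseteq b$, every other coordinate can be extended to force $d_s\subseteq\dot a$.

For a scheme through the $D_n$, put $a^*=\bigcup_sd_s$ and $\cB^*=\bigcup_j\cH_j^{[\emptyset]}=\bigcup_t\cB_{q^t}$. Then $a^*\subseteq a^t$ and $a^*\notin\cH^t_n$ for all $t$ and $n$. So $(a^*,\cB^*)$ is a condition below every $q^t$.
\end{proof}

\paragraph{Putting the models together.}
We can now prove the results stated in the introduction.

\begin{proof}[Proof of theorem \ref{main}]
Force over $\W$ with the posets in the following table. The first eight rows list all the sets $\Sigma$ in (i), and the last row is (ii).
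\begin{center}
\small
\begin{tabular}{l|l|l}
poset & holds for all sets, besides \textsc{Sacks} & fails\\ \hline
$\Quf\times\Qbd$ & none & \textsc{Silver}, \textsc{Miller}\\
$\Quf$ & \textsc{Miller} & \textsc{Silver}, \textsc{Laver}\\
$\Qbd\times\Qsl$ & \textsc{Silver} & \textsc{Miller}, \textsc{Lebesgue}\\
$\Qfl\times\Qsl$ & \textsc{Silver}, \textsc{Miller} & \textsc{Baire}, \textsc{Lebesgue}, \textsc{Laver}\\
$\Qbd$ & \textsc{Silver}, \textsc{Lebesgue} & \textsc{Miller}\\
$\Qfl$ & \textsc{Silver}, \textsc{Miller}, \textsc{Lebesgue} & \textsc{Baire}, \textsc{Laver}\\
$\D_1$ & \textsc{Silver}, \textsc{Miller}, \textsc{Baire} & \textsc{Lebesgue}, \textsc{Laver}\\
$\D_0$ & \textsc{Silver}, \textsc{Miller}, \textsc{Baire}, \textsc{Lebesgue} & \textsc{Laver}\\ \hline
$\Qsl$ & \textsc{Silver}, \textsc{Miller}, \textsc{Laver}, \textsc{Ramsey} & \textsc{Baire}, \textsc{Lebesgue}
\end{tabular}
\end{center}
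The rows for $\D_0$ and $\D_1$ follow from corollary \ref{Dmodels} and (\ref{diagram}). In the other rows, PSP and the middle column follow from lemmas \ref{slalombalanced}, \ref{filterbalanced}, \ref{balanced} and \ref{criterion}, together with (\ref{diagram}). Note that PSP implies $\all{Sacks}$.

The last column follows from lemmas \ref{slalomfails} and \ref{filterfails}. A counterexample added by one factor of a product remains a counterexample, because no reals are added. In each row, every property not mentioned implies one in the last column, and so fails too.
\end{proof}

\begin{proof}[Proof of corollary \ref{pairs}]
If the hypothesis is one of the five properties in theorem \ref{main}(i), let $\Sigma$ be its closure under (\ref{diagram}). If it is \textsc{Ramsey} or \textsc{Laver}, the only conclusions to exclude are \textsc{Baire} and \textsc{Lebesgue}, and theorem \ref{main}(ii) applies.
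\end{proof}

\section{Concluding remarks and open questions}
Of the eighteen truth assignments compatible with (\ref{diagram}), nine make $\all{Laver}$ false. All nine are consistent with ZF+DC relative to an inaccessible: eight by theorem \ref{main}(i), and the one in which everything fails by the axiom of choice. Of the other nine, one holds in Solovay's model and one in the model of theorem \ref{main}(ii). We leave the remaining seven open.

\begin{itemize}
\item[(Q1)] Does $\all{Laver}$ imply $\all{Silver}$, or even $\all{Ramsey}$, in ZF+DC? A model of $\all{Laver}\wedge\neg\all{Silver}$ would show that (\ref{diagram}) accounts for all implications between two of the seven statements. At low projective levels Laver measurability is known to behave differently from the Ramsey property; see \cite{FFK14} and \cite{ST25}.
\item[(Q2)] Assume $\all{Ramsey}$. Can exactly one of $\all{Baire}$ and $\all{Lebesgue}$ hold? Each of our posets which separates measure from category adds a set that is not Laver measurable.
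\item[(Q3)] Our models have the same reals as $\W$, so none of the counterexamples is projective. Can the promises of section \ref{withbaire} be combined with the coding methods of \cite{FS20}, to get a projective set which is not Ramsey while all projective sets are Lebesgue measurable and have the Baire property?
\end{itemize}

\begin{thebibliography}{FFK14}
\bibitem[BJ95]{BJ95} T. Bartoszy\'nski, H. Judah, \emph{Set Theory: On the Structure of the Real Line}, A K Peters, 1995.
\bibitem[BHL05]{BHL05} J. Brendle, L. Halbeisen, B. L\"owe, Silver measurability and its relation to other regularity properties, \emph{Math. Proc. Cambridge Philos. Soc.} 138 (2005).
\bibitem[BL99]{BL99} J. Brendle, B. L\"owe, Solovay-type characterizations for forcing-algebras, \emph{J. Symbolic Logic} 64 (1999).
\bibitem[DT98]{DT98} C. A. Di Prisco, S. Todorcevic, Perfect-set properties in $L(\mathbb R)[U]$, \emph{Adv. Math.} 139 (1998).
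\bibitem[FFK14]{FFK14} V. Fischer, S. D. Friedman, Y. Khomskii, Cicho\'n's diagram, regularity properties and $\mathbf\Delta^1_3$ sets of reals, \emph{Arch. Math. Logic} 53 (2014).
\bibitem[FS20]{FS20} S. D. Friedman, D. Schrittesser, Projective measure without projective Baire, \emph{Mem. Amer. Math. Soc.} 267 (2020), no. 1298.
\bibitem[HS17]{HS17} H. Horowitz, S. Shelah, Madness and regularity properties, arXiv:1704.08327.
\bibitem[Ke77]{Ke77} A. S. Kechris, On a notion of smallness for subsets of the Baire space, \emph{Trans. Amer. Math. Soc.} 229 (1977).
\bibitem[La14]{La14} G. Laguzzi, On the separation of regularity properties of the reals, \emph{Arch. Math. Logic} 53 (2014); arXiv:2004.11719.
\bibitem[LZ20]{LZ20} P. B. Larson, J. Zapletal, \emph{Geometric Set Theory}, Amer. Math. Soc., 2020.
\bibitem[Ma77]{Ma77} A. R. D. Mathias, Happy families, \emph{Ann. Math. Logic} 12 (1977).
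\bibitem[Mi84]{Mi84} A. W. Miller, Rational perfect set forcing, \emph{Contemp. Math.} 31 (1984).
\bibitem[ST25]{ST25} D. Schrittesser, A. T\"ornquist, The happy coexistence of mad families and Laver measurability, arXiv:2510.21374.
\bibitem[Sh84]{Sh84} S. Shelah, Can you take Solovay's inaccessible away?, \emph{Israel J. Math.} 48 (1984).
\bibitem[Sh85]{Sh85} S. Shelah, On measure and category, \emph{Israel J. Math.} 52 (1985).
\bibitem[So70]{So70} R. M. Solovay, A model of set-theory in which every set of reals is Lebesgue measurable, \emph{Ann. of Math.} 92 (1970).
\bibitem[Sp57]{Sp57} E. Specker, Zur Axiomatik der Mengenlehre (Fundierungs- und Auswahlaxiom), \emph{Z. Math. Logik Grundlagen Math.} 3 (1957).
\end{thebibliography}

\end{document}
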